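\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{lm}[thry]{Lemma}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\X{{\cal X}}
\def\pf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\bigskip}

\begin{document}
\title{The K\"ahler locus of a family of compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, if one fibre of a holomorphic family of compact complex manifolds is K\"ahler, then the very general fibre is K\"ahler. For families over a curve this is a conjecture of Demailly and P\u aun. For higher dimensional bases we obtain their conjecture with locally closed exceptional sets. The proof has two parts:
\begin{enumerate}
\item A Nakai--Moishezon criterion for limits of K\"ahler classes, on a fibre which is not known to be K\"ahler.
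\item A bound for the minimal Gauduchon degree of a K\"ahler class of volume one, which turns out to be a superharmonic function of the parameter.
\end{enumerate}
The second part resembles an idea which Teleman used to describe the positive cone of a non-K\"ahlerian surface.
\end{abstract}

\section{Introduction}

By a {\it family} we mean a proper holomorphic submersion $\pi:\X\to S$ onto a connected complex manifold, with connected fibres $X_t$ of dimension $n\geq2$. This article deals with the following question:

\medskip
{\it If one fibre of a family is K\"ahler, how large can the set of non-K\"ahler fibres be?}
\medskip

The {\it K\"ahler locus} $U:=\{t\in S\,|\ X_t\hbox{ is K\"ahler}\}$ is open \cite{KS}, and Hironaka's example \cite{Hi} shows that it need not be closed. Demailly and P\u aun conjectured that a non-empty $U$ always contains the complement of a countable union of proper analytic subsets, and that on this complement the K\"ahler cones are invariant under parallel transport \cite[Conjecture 5.1]{DP}. They proved the invariance when {\it all} fibres are K\"ahler.

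The conjecture is known for surfaces, where being K\"ahler is a topological property \cite{Bu1}, \cite{La}, and for tori \cite{Ca}. Limits of projective manifolds were studied by Popovici \cite{Po}, Barlet \cite{Ba2} and Rao--Tsai \cite{RT}. Their methods use divisors or line bundles and produce Moishezon fibres. To our knowledge, for arbitrary families it was not even known that $U$ is dense.

\begin{thry}\label{main} Let $\pi:\X\to S$ be a family with at least one K\"ahler fibre. There is a set $\Sigma\subset S$, contained in a countable union of locally closed complex submanifolds of positive codimension, such that
\begin{enumerate}
\item $X_t$ is K\"ahler for every $t\notin\Sigma$,
\item parallel transport along any path in $S\setminus\Sigma$, for the $(1,1)$-part of the Gauss--Manin connection, maps K\"ahler cone onto K\"ahler cone.
\end{enumerate}
In particular, if $\dim S=1$, all but countably many fibres are K\"ahler.
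\end{thry}

For $\dim S=1$ this is exactly the conjecture. We point out two things which we do {\it not} prove. For $\dim S\geq2$ our exceptional sets are only shown to be locally closed, whereas \cite{DP} asks for analytic subsets of $S$. Moreover, we do not decide whether the fibres over $\Sigma$ belong to Fujiki's class ${\cal C}$.

We have to solve two problems at a boundary point of $U$.

\begin{enumerate}
\item {\it Prevent the K\"ahler classes of volume one from escaping to infinity.}

Our argument has an analogue in Teleman's description of the positive cone of a non-K\"ahlerian surface \cite{Te}. He slides a class along a direction (an exact positive class) which does not change its degrees on curves and increases its square. Buchdahl's numerical criterion \cite{Bu2} then keeps the class in the cone, and Gauduchon degrees control the pseudo-effective classes.

On a K\"ahler manifold the real parts of holomorphic 2-forms play the role of this direction. They do not change degrees on curves, and they can only increase the higher intersection numbers. (The same positivity occurs in the study of Hermitian-symplectic metrics \cite{DiP}.) Sliding along them carries a K\"ahler class to the nearby general fibres. We will see that the resulting family of classes is {\it harmonic} at its starting point. Therefore the minimal Gauduchon degree in volume one is superharmonic. If it blew up, it would do so at a polynomial rate, which a superharmonic function cannot do.

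\item {\it Show that the limit class is K\"ahler.}

The criterion of \cite{DP} cannot be applied, because it presupposes a K\"ahler metric. The usual Monge--Amp\`ere mass bounds are not available either, since they fail on general compact complex manifolds \cite{XZ}. As in \cite{DP} we concentrate mass along the diagonal, but we use only the maximum principle, in the spirit of \cite{De2}. This gives a function $\Phi(x,y)$ with a pole along the diagonal. We regard it as a map from the manifold to a compact space of potentials. By Siu's theorem the fibres of this map lie in proper subvarieties, and this allows an induction on the dimension.
\end{enumerate}

\section{The Demailly--P\u aun criterion and the Gauduchon degree}

We put $dd^c:=i\partial\bar\partial$. Recall the following criterion.

\begin{thry}\label{NM} {\rm \cite[Theorem 4.2]{DP}} Let $\kappa$ be a K\"ahler class on a compact K\"ahler manifold. A real $(1,1)$-class $\alpha$ is K\"ahler if and only if $(\alpha+s\kappa)^k\cdot Z>0$ for every $s\geq0$ and every irreducible subvariety $Z$ of dimension $k\geq1$.
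\end{thry}

Over a small open subset of $S$ we trivialize the family smoothly, with fibre $X$, and we fix a norm on $H:=H^2(X,\R)$. For $t\in U$ the Hodge decomposition gives
$$H=H^{1,1}_t\oplus W_t\ ,\qquad W_t:=\{[\tau+\bar\tau]\,|\ \tau\in H^0(X_t,\Omega^2)\}\ .$$
We will use the following standard facts \cite{KS}, \cite[Chapters 9, 10]{Vo}. Both summands depend smoothly on $t\in U$. The pairs $(t,\alpha)$ with $\alpha$ K\"ahler form an open subset of the bundle $H^{1,1}$, and locally on $U$ there are smooth families of K\"ahler metrics. The Hodge bundles $F^2\subset F^1\subset H\otimes\C$ are holomorphic, and the derivatives of a section of $F^2$ belong to $F^1$.

A family of classes $\alpha_s\in H^{1,1}_{t(s)}$ along a piecewise smooth path in $U$ is {\it parallel} if $\dot\alpha_s\in W_{t(s)}$. This is the transport which appears in Theorem \ref{main}.

\begin{lm}\label{slide} Let $t\in U$, $\alpha\in H^{1,1}_t$, $w\in W_t$, and let $Z$ be an effective $k$-cycle of $X_t$. Then $\alpha^{k-1}\cdot w\cdot Z=0$. If $\alpha$ is K\"ahler, then $(\alpha+w)^k\cdot Z\geq\alpha^k\cdot Z$.
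\end{lm}
\pf The first statement holds for reasons of type. For a K\"ahler form $\omega\in\alpha$ and $w=[\tau+\bar\tau]$ one has
$$(\alpha+w)^k\cdot Z=\sum_j\frac{k!}{j!\,j!\,(k-2j)!}\int_Z\omega^{k-2j}\wedge\tau^j\wedge\bar\tau^j\ ,$$
and all the terms are non-negative.\qed

In particular $\alpha_s^k\cdot Z$ is constant for a parallel family, as long as the homology class $Z$ is represented by effective cycles of the fibres. Thus the volume $\alpha_s^n$ is always constant.

\begin{dt} A point $t_0\in S$ is called general if the following hold.
\begin{itemize}
\item[\rm(G1)] $h^{0,1}(X_t)$ is constant near $t_0$.
\item[\rm(G2)] For every irreducible subvariety $Z\subset X_{t_0}$ of positive dimension there are a neighborhood $D$ of $t_0$, a proper holomorphic submersion ${\cal Y}\to D$ with connected fibres $Y_t$, a holomorphic map $g:{\cal Y}\to\X$ over $D$, and an effective divisor $E\subset{\cal Y}$ containing no fibre, such that ${\cal O}(-E)$ is $g$-ample and $g$ maps $Y_{t_0}$ bimeromorphically onto $Z$.
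\end{itemize}
We denote by $\Sigma$ the set of non-general points.
\end{dt}

In (G2) the map $g|_{Y_t}$ is generically finite for $t$ close to $t_0$. So $g_*[Y_t]$ is a non-zero effective cycle of $X_t$ homologous to $Z$. Note also that $Y_t$ is K\"ahler when $t\in U$.

\begin{lm}\label{thin} $\Sigma$ is contained in a countable union of locally closed complex submanifolds of positive codimension.
\end{lm}
\pf By Grauert's semicontinuity theorem, (G1) holds outside a proper analytic subset. Let $q:{\cal B}\to S$ be the relative Barlet space of cycles in the fibres \cite{Ba1}. It has a countable topology, and the support ${\cal Z}$ of the universal cycle is proper over ${\cal B}$.

Let $B\subset{\cal B}$ be a sufficiently small connected, locally closed submanifold. The reduced space ${\cal Z}|_B$ has a resolution ${\cal Y}$ which is the blow up of a coherent ideal with nowhere dense zero set \cite{BM}. The corresponding divisor $E$ has ${\cal O}(-E)$ relatively ample. Outside a nowhere dense analytic subset $B'\subset B$, the map ${\cal Y}\to B$ is a submersion, $E$ contains no component of a fibre, and the fibre over $b$ is mapped bimeromorphically onto the support of the cycle $b$. We repeat the construction on the strata of $B'$. By induction on the dimension, ${\cal B}$ is covered by countably many manifolds $B$ which carry such simultaneous resolutions.

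If $q|_B$ is a submersion at $b=[Z]$, the restriction of ${\cal Y}$ to a local section through $b$ gives (G2) for $Z$. Hence (G2) holds outside the critical values of the maps $q|_B$. Stratifying the critical sets by rank, one sees that these values form a set of the required type.\qed

\begin{lm}\label{eff} Along a path in $U\setminus\Sigma$, the set of homology classes of effective $k$-cycles is constant.
\end{lm}
\pf Fix a homology class. The set of parameters for which it is effective is open by (G2). The volumes of the representing cycles, with respect to a local smooth family of K\"ahler metrics, are cohomological and hence locally bounded. So this set is closed by Bishop's compactness theorem \cite{Bi}.\qed

\begin{pr}\label{harm} Suppose $\dim S=1$. Every $t_1\in U$ has a disc neighborhood $D\subset U$ such that $H=H^{1,1}_t\oplus W_{t'}$ for all $t,t'\in D$, and the projections $P_{t',t}:H^{1,1}_{t'}\to H^{1,1}_t$ along $W_{t'}$ have the following properties.
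\begin{enumerate}
\item If $t,t'\notin\Sigma$ and $\alpha\in H^{1,1}_{t'}$ is K\"ahler, then $P_{t',t}\alpha$ is K\"ahler and $(P_{t',t}\alpha)^n\geq\alpha^n$.
\item For every $\alpha\in H^{1,1}_{t'}$, the Laplacian of the map $t\mapsto P_{t',t}\alpha\in H$ vanishes at $t=t'$.
\end{enumerate}
\end{pr}
\pf The direct sum decomposition holds by continuity, and $P_{t',t}$ is smooth in $(t',t)$.

1. Fix a K\"ahler class $\kappa$ on $X_{t_1}$. For $D$ small, the classes $\kappa':=P_{t_1,t'}\kappa$ and $P_{t',t}\kappa'$ are K\"ahler for all $t,t'\in D$. Let $Z\subset X_t$ be irreducible of dimension $k\geq1$. Since $\Sigma$ is countable, $D\setminus\Sigma$ is path connected. By Lemma \ref{eff}, $Z$ is homologous to an effective cycle $Z'$ of $X_{t'}$, which is non-zero because $[Z]\neq0$. For $s\geq0$, Lemma \ref{slide} on $X_{t'}$ gives
$$(P_{t',t}\alpha+sP_{t',t}\kappa')^k\cdot Z\geq(\alpha+s\kappa')^k\cdot Z'>0\ .$$
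Both claims follow, the first one by Theorem \ref{NM}.

2. Put $\alpha_t:=P_{t',t}\alpha$. This is a smooth section of the holomorphic subbundle $F^1$, so $\xi:=\partial\alpha_t/\partial\bar t$ is a section of $F^1$ as well. All derivatives of $\alpha_t$ belong to the fixed space $W_{t'}\otimes\C$. Hence
$$\xi(t')\in F^1_{t'}\cap(W_{t'}\otimes\C)=F^2_{t'}\ .$$
The class of $\partial\xi/\partial t$ modulo $F^1$ depends only on the value of $\xi$ at the point considered, so it vanishes at $t'$ by Griffiths transversality. Thus $\partial^2\alpha_t/\partial t\partial\bar t$ at $t'$ belongs to $F^1_{t'}$. Being real, it belongs to $H^{1,1}_{t'}\cap W_{t'}=0$.\qed

The next lemma gives estimates which are uniform near a point $t_0$, even if $t_0\notin U$. Recall that every conformal class of Hermitian metrics contains a Gauduchon metric, unique up to scale \cite{G}. The conformal factor spans the kernel of an elliptic operator, and this kernel is always one-dimensional. So there is locally a smooth family of Gauduchon forms $\omega_t$ on the fibres.

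\begin{lm}\label{degree} Suppose that $t_0$ satisfies {\rm(G1)}. There are a neighborhood $D$ of $t_0$, a constant $C$, a linear form $\ell$ on $H$, and closed real 2-forms $a_t(c)\in c$ which are linear in $c\in H$ and smooth in $t\in D$, such that for $t\in D\cap U$:
\begin{enumerate}
\item $a_t(\alpha)$ has type $(1,1)$ on $X_t$ for every $\alpha\in H^{1,1}_t$.
\item For every K\"ahler form $\omega$ on $X_t$, with class $\alpha$, one has
$$C^{-1}\|\alpha\|\leq\ell(\alpha)\leq C\|\alpha\|\ ,\qquad\int_X\omega\wedge\omega_t^{n-1}\leq C\|\alpha\|\ .$$
\end{enumerate}
\end{lm}
\pf Choose closed real representatives $\tilde c$ depending linearly on $c$. By (G1), the Green operator $G_t$ of the Dolbeault Laplacian on $(0,1)$-forms is smooth in $t$ \cite{KS}. Put
$$u:=-G_t\bar\partial_t^*(\tilde c^{\,0,2})\ ,\qquad a_t(c):=\tilde c+d(u+\bar u)\ .$$
If $t\in U$ and $c\in H^{1,1}_t$, then $\tilde c^{\,0,2}$ is $\bar\partial_t$-exact, so $\bar\partial_tu=-\tilde c^{\,0,2}$. This proves 1.

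Consider the degree $\ell_t(c):=\int_Xa_t(c)\wedge\omega_t^{n-1}$. By the $dd^c$-lemma on $X_t$ and the Gauduchon condition, $\ell_t(\alpha)=\int_X\omega\wedge\omega_t^{n-1}$. This is the mass of the positive form $\omega$, which bounds the norm of its class. Hence $\ell_t(\alpha)\geq c_0\|\alpha\|$ with a uniform $c_0>0$. It suffices to put $\ell:=\ell_{t_0}$ and to shrink $D$ so that $\|\ell_t-\ell\|\leq c_0/2$.\qed

\section{Pseudo-effectiveness and positiveness on a limit fibre}

The purpose of this section is to prove the following criterion.

\begin{thry}\label{limit} Let $t_0$ be a general point, let $t_j\to t_0$, and let $\alpha_j$ be K\"ahler classes on $X_{t_j}$ converging to $\alpha\in H$. Suppose that $\alpha^k\cdot Z>0$ for every irreducible subvariety $Z\subset X_{t_0}$ of dimension $k\geq1$. Then $\alpha$ contains a K\"ahler form of $X_{t_0}$.
\end{thry}

By Lemma \ref{degree}, the $(1,1)$-forms $a_j:=a_{t_j}(\alpha_j)$ converge smoothly to a closed $(1,1)$-form $a\in\alpha$ on $X_{t_0}$. We will show that $a+dd^c\rho>0$ for a smooth function $\rho$. Quasi-plurisubharmonic (quasi-psh) functions are never identically $-\infty$ in what follows.

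\begin{pr}\label{pole} Under the assumptions of Theorem \ref{limit}, let $Z\subset X_{t_0}$ be irreducible of dimension $k\geq1$, let $g:Y=Y_{t_0}\to Z$ be given by {\rm(G2)}, and put $\beta:=g^*a$. There exist $b>0$ and a quasi-psh function $\Phi$ on $Y\times Y$ such that
\begin{equation}\label{Phi}
p_1^*\beta+p_2^*\beta+dd^c\Phi\geq0\ ,\qquad\Phi(x,y)\leq b\log{\rm dist}(x,y)+C\ .
\end{equation}
\end{pr}
\pf Let $M_t$ be the blow up of $Y_t\times Y_t$ along the diagonal. These manifolds form a family of dimension $N=2k$. Fix a Hermitian form $\varpi$ on its total space. Let $\sigma$ be the canonical section of the line bundle of the exceptional divisor, which we endow with a Hermitian metric.

Let $\theta_j$ be the pull back of $p_1^*g^*a_j+p_2^*g^*a_j$ to the K\"ahler manifold $M_{t_j}$. Its class is semipositive, and its volume $\binom{2k}{k}(\alpha_j^k\cdot Z)^2$ is at least some $V>0$ for large $j$. Choose K\"ahler forms $\kappa_j\leq\varpi/j$ on $M_{t_j}$. Then $\theta_j+\kappa_j$ lies in a K\"ahler class of volume at least $V$.

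Put $\psi_j:=\log(|\sigma|^2+j^{-2})$. One has $dd^c\psi_j\leq C\varpi+R_j$, where
$$R_j:=\frac{j^{-2}}{(|\sigma|^2+j^{-2})^2}\ i\langle\nabla\sigma,\nabla\sigma\rangle$$
is semipositive of rank at most one. Since $\sigma$ vanishes transversally, the integrals $\int_{M_{t_j}}R_j\wedge\varpi^{N-1}$ are bounded. For $0<b\leq1$ we obtain
$$\theta_j+\kappa_j+b\,dd^c\psi_j\leq C\varpi+bR_j\ ,$$
$$(C\varpi+bR_j)^N=C^N\varpi^N+NC^{N-1}b\,R_j\wedge\varpi^{N-1}\ .$$
So we can fix $b,r>0$, independent of $j$, such that the integral of $(C\varpi+bR_j)^N$ over $\{|\sigma|\leq2r\}$ is less than $V/2$. There is then a smooth positive volume form $\mu_j$ of total mass $\int(\theta_j+\kappa_j)^N$ with
$$\mu_j>(C\varpi+bR_j)^N\quad\hbox{on }\{|\sigma|\leq r\}\ .$$
By Yau's theorem \cite{Y} there is a smooth $\Phi_j$ with $\sup\Phi_j=0$ and
$$\theta_j+\kappa_j+dd^c\Phi_j>0\ ,\qquad(\theta_j+\kappa_j+dd^c\Phi_j)^N=\mu_j\ .$$
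At a maximum point of $\Phi_j-b\psi_j$ one has $0<\theta_j+\kappa_j+dd^c\Phi_j\leq C\varpi+bR_j$. So this point satisfies $|\sigma|>r$, and therefore
$$\Phi_j\leq b\psi_j-b\log r^2\quad\hbox{everywhere.}$$

In holomorphic charts $(z,t)$ of the family, the functions $\Phi_j+C|z|^2$ are psh in $z$. Since $\sup\Phi_j=0$ and the fibres are connected, a subsequence converges in $L^1_{\rm loc}$ in every chart. The limit is a quasi-psh function on $M_{t_0}$, bounded above by $b\log|\sigma|^2+C$. It descends to $Y\times Y$, and satisfies (\ref{Phi}) because $|\sigma|$ is comparable to the distance to the diagonal.\qed

\begin{pr}\label{glue} Let $Y$ be a compact connected complex manifold, $\beta$ a closed real $(1,1)$-form, and $\gamma$ a smooth semipositive $(1,1)$-form. Suppose that
\begin{enumerate}
\item there is a quasi-psh function $\Phi$ satisfying (\ref{Phi}),
\item every proper analytic subset of $Y$ has a neighborhood on which $\beta+dd^c\rho\geq c\gamma$, for some smooth function $\rho$ and some $c>0$.
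\end{enumerate}
Then $\beta+dd^c\psi\geq\delta\gamma$ on $Y$ for some quasi-psh function $\psi$ and some $\delta>0$.
\end{pr}
\pf Fix a smooth probability volume form $\nu_0$. The set ${\cal P}$ of quasi-psh functions $f$ with $\beta+dd^cf\geq0$ and $\int f\nu_0=0$ is compact in $L^1$. For $f\in{\cal P}$, let $E(f)$ be the set of points where the Lelong number of $f$ is at least $b$. It is a proper analytic subset \cite{Si}. Lelong numbers are upper semicontinuous jointly in the function and the point. So, for every open set $O\subset Y$, the condition $E(f)\subset O$ is open in ${\cal P}$.

By the second assumption and compactness, there are finitely many open sets $O_i\Subset O_i'$, bounded smooth functions $\rho_i$ on $O_i'$, and a constant $c>0$, such that
$$\beta+dd^c\rho_i\geq c\gamma\ \hbox{ on }O_i'\ ,$$
and the open sets ${\cal P}_i:=\{f\,|\ E(f)\subset O_i\}$ cover ${\cal P}$.

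Integrals against smooth probability volume forms separate the points of the compact space ${\cal P}$. Hence we can find such forms $\nu_1,\dots,\nu_m$ and $\eta>0$ with the following property. Put $h(f):=(\int f\nu_l)_{1\leq l\leq m}\in\R^m$. Then, for every $q\in\R^m$, the set $\{f\,|\ |h(f)-q|<\eta\}$ is contained in some ${\cal P}_{i(q)}$. Choose $R$ with $h({\cal P})\subset[-R,R]^m$, and a finite set $Q\subset[-R,R]^m$ which is $\eta/2$-dense in this cube.

The functions $\varphi_l(x):=\int\Phi(x,y)\nu_l(y)$, $0\leq l\leq m$, are quasi-psh and satisfy $\beta+dd^c\varphi_l\geq0$. They are all finite on $Y^0:=\{x\,|\ \Phi(x,\cdot)\not\equiv-\infty\}$, and all equal to $-\infty$ on its complement. For $x\in Y^0$ put
$$f_x:=\Phi(x,\cdot)-\varphi_0(x)\in{\cal P}\ ,\qquad h(x):=h(f_x)=(\varphi_l(x)-\varphi_0(x))_{1\leq l\leq m}\ .$$
The essential point is that $x\in E(f_x)$ by (\ref{Phi}), however negative $\varphi_0(x)$ may be. Therefore
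\begin{equation}\label{loc}
|h(x)-q|<\eta\ \Longrightarrow\ x\in O_{i(q)}\ .
\end{equation}

Put $o:=(-R,\dots,-R)$, $\lambda:=1/(4mR)$, and define on $Y^0$
$$u:=\varphi_0+\lambda|h-o|^2\ ,\qquad w_q:=u-\lambda|h-q|^2\quad(q\in Q)\ .$$
The difference $w_q-\varphi_0$ is affine in $h$, with coefficients $2\lambda(q_l+R)\in[0,1/m]$. So $w_q$ is a convex combination of $\varphi_0,\dots,\varphi_m$ plus a constant. It extends to $Y$ and satisfies $\beta+dd^cw_q\geq0$. Choose $\varepsilon>0$ with $\varepsilon|\rho_i|\leq\lambda\eta^2/4$ for all $i$, and put
$$\tilde\psi(x):=\max\{w_q(x)+\varepsilon\rho_{i(q)}(x)\,|\ q\in Q,\ x\in O'_{i(q)}\}$$
on $Y^0$, and $\tilde\psi:=-\infty$ elsewhere.

Let $x\in Y^0$. There is $q\in Q$ with $|h(x)-q|\leq\eta/2$. By (\ref{loc}) it takes part in the maximum, and its term is at least $u(x)-\lambda\eta^2/2$. On the other hand, if $x\in O'_{i(q)}\setminus O_{i(q)}$, then by (\ref{loc}) the term of $q$ is at most $u(x)-3\lambda\eta^2/4$, so it is irrelevant.

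It follows that, near any $x_0\in Y$, the function $\tilde\psi$ is the maximum of the terms with $x_0\in O'_{i(q)}$. Each of these terms satisfies $(1+\varepsilon)\beta+dd^c(\cdot)\geq\varepsilon c\gamma$, hence so does $\tilde\psi$. We take $\psi:=\tilde\psi/(1+\varepsilon)$.\qed

\noindent{\bf Proof of Theorem \ref{limit}:} We show by induction on $k$ that every analytic subset $Z\subset X_{t_0}$ of dimension at most $k$ has a neighborhood on which $a+dd^c\rho>0$ for a smooth function $\rho$. This is clear for $k=0$, and the case $Z=X_{t_0}$ is the theorem.

Let $Z_i$ be a $k$-dimensional component of $Z$, and let $g:Y\to Z_i$ be given by (G2). Put $\beta:=g^*a$ and $\gamma:=g^*\omega_{t_0}$. A proper analytic subset of $Y$ is mapped onto an analytic set of dimension less than $k$. So the induction hypothesis and Proposition \ref{pole} allow us to apply Proposition \ref{glue}, which gives $\beta+dd^c\psi\geq\delta\gamma$.

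Since ${\cal O}(-E)$ is $g$-ample, $\gamma+\varepsilon\,dd^c\log|\sigma_E|^2$ dominates a Hermitian form of $Y$, for a suitable metric on ${\cal O}(E)$ and small $\varepsilon>0$. Hence $\psi+\delta\varepsilon\log|\sigma_E|^2$ is the potential of a K\"ahler current. By Demailly's regularization theorem \cite{De1} we can replace it by a potential with analytic singularities. We may also add a small multiple of a quasi-psh function with logarithmic poles along any given proper analytic subset \cite[Lemma 2.1]{DP}.

In this way we obtain a proper analytic subset $A_i\subset Z_i$, containing $Z_i\cap{\rm Sing}\,Z$, and a smooth function $\psi_i$ on $Z_i\setminus A_i$, such that $a+dd^c\psi_i>0$ on $Z_i\setminus A_i$ and $\psi_i\to-\infty$ along $A_i$.

We conclude with the gluing argument of \cite[Proposition 3.3]{DP}. Let $A$ be the union of the $A_i$ and of the components of $Z$ of smaller dimension. By induction, $a+dd^c\rho_A>0$ near the closure of a neighborhood $N$ of $A$. For a large constant $K$ one has $\psi_i+K>\rho_A+1$ on $Z_i\cap\partial N$. Take the regularized maximum of $\psi_i+K$ and $\rho_A$ on $Z_i\cap N$, and $\psi_i+K$ on $Z_i\setminus N$. The resulting function equals $\rho_A$ near $A$. We extend it to a smooth function $\rho'$ on $X_{t_0}$ which equals $\rho_A$ on a neighborhood $N'$ of $A$. Then $a+dd^c\rho'$ is positive on $N'$ and on the tangent spaces of the manifold $Z\setminus A$.

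Let $\chi\geq0$ be a smooth function which vanishes near $A$ and equals $1$ outside $N'$. For $K'$ large, $\rho:=\rho'+K'\chi\,{\rm dist}(\cdot,Z)^2$ satisfies $a+dd^c\rho>0$ at all points of $Z$, hence near $Z$.\qed

\begin{co}\label{closed} Let $t:[0,s_0]\to S\setminus\Sigma$ be a piecewise smooth path, and let $\alpha_s$, $s<s_0$, be a parallel family of K\"ahler classes which has a limit as $s\to s_0$. Then $t(s_0)\in U$ and the limit is a K\"ahler class.
\end{co}
\pf Let $Z\subset X_{t(s_0)}$ be irreducible of dimension $k\geq1$. By (G2), for $s$ near $s_0$ its class is represented by a non-zero effective cycle of $X_{t(s)}$. So $\alpha_s^k\cdot Z$ is positive, and it is constant by Lemma \ref{slide}. Now apply Theorem \ref{limit}.\qed

\section{Applications}

\subsection{Families over a curve}

In this subsection $\dim S=1$, so $\Sigma$ is countable. We fix a point $t_0$ satisfying (G1), and a coordinate $t$ centered at $t_0$ such that Lemma \ref{degree} holds on a neighborhood of the closed unit disc $\bar D$. All constants are uniform on $D$. We denote by $D'$ the disc $|t|<1/2$.

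\begin{lm}\label{speed} Let $\alpha_s$ be a parallel family of K\"ahler classes of volume $V$ along a unit speed path in $D\cap U$. Then $\|\dot\alpha_s\|\leq CV^{-1}\|\alpha_s\|^{n+1}$.
\end{lm}
\pf Write $\dot\alpha_s=[\tau+\bar\tau]$ with $\tau$ holomorphic, and put $\|\tau\|:=\sup|\tau|_{\omega_t}$. We estimate the number
$$I:=[\tau]\cdot\dot\alpha_s\cdot\alpha_s^{n-2}=[\tau]\cdot[\bar\tau]\cdot\alpha_s^{n-2}$$
in two ways.

Put $a:=a_{t(s)}(\alpha_s)$, and let $\Pi_s$ be the projection onto the $(0,2)$-forms of $X_{t(s)}$. Differentiating $\Pi_sa=0$ gives $\Pi_s\dot a=-\dot\Pi_sa$. The form $\dot a$ is closed and represents $\dot\alpha_s$. Therefore
$$I=\int_X\tau\wedge\Pi_s\dot a\wedge a^{n-2}\leq C\|\tau\|\,\|\alpha_s\|^{n-1}\ .$$

Let $\nu$ be the probability measure proportional to $\omega_t^n$. By Yau's theorem there is a K\"ahler form $\omega\in\alpha_s$ with $\omega^n=V\nu$. Put $T:={\rm tr}_{\omega_t}\omega$. Then $\int T\nu\leq C\|\alpha_s\|$ by Lemma \ref{degree}, and $|\tau|_\omega\geq|\tau|_{\omega_t}/T$. By H\"older's inequality,
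$$I=c_n\int_X|\tau|_\omega^2\,\omega^n\geq c_nV\,\frac{\big(\int|\tau|_{\omega_t}^{2/3}\,\nu\big)^3}{\big(\int T\nu\big)^2}\geq cV\,\frac{\|\tau\|^2}{\|\alpha_s\|^2}\ .$$
In the last step we used the sub-mean value inequality for the holomorphic coefficients of $\tau$. Comparing the two estimates gives $\|\tau\|\leq CV^{-1}\|\alpha_s\|^{n+1}$. Finally, $\|\dot\alpha_s\|\leq C\|\tau\|$.\qed

\begin{lm}\label{radius} There is $c>0$ with the following property. If $t\in D'\setminus\Sigma$ and $\alpha$ is a K\"ahler class on $X_t$ with $\alpha^n\geq1/2$, then every general point at distance less than $c\|\alpha\|^{-n}$ from $t$ belongs to $U$.
\end{lm}
\pf The condition $\alpha^n\geq1/2$ bounds $\|\alpha\|$ from below. Since $\Sigma$ is countable, for small $c$ such a point is joined to $t$ by a circular arc in $D\setminus\Sigma$ of length less than $2c\|\alpha\|^{-n}$. Transport $\alpha$ along this arc, for as long as it remains a K\"ahler class. By Lemma \ref{speed}, for small $c$ the norm stays below $2\|\alpha\|$ and the speed stays bounded. Hence the classes have a limit at the end of the maximal interval, and this limit is K\"ahler by Corollary \ref{closed}. Being K\"ahler is an open condition, so the transport reaches the end of the arc.\qed

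Let ${\cal N}$ be the closure, in $(D\cap U)\times H$, of the set of pairs $(t,\alpha)$ with $t\notin\Sigma$ and $\alpha$ a K\"ahler class on $X_t$. We define the {\it minimal degree} by
$$f(t):=\min\{\ell(\alpha)\,|\ (t,\alpha)\in{\cal N},\ \alpha^n\geq1\}\ ,\qquad t\in D\cap U\ .$$
This set is non-empty, because a K\"ahler class on $X_t$ is a limit of K\"ahler classes on general fibres. By Lemma \ref{degree}, $\ell$ is comparable to the norm on ${\cal N}$. So the minimum is attained, and $f$ is positive and lower semicontinuous.

\begin{pr}\label{super} The function $f$ is superharmonic on $D\cap U$.
\end{pr}
\pf Let $t_1\in D\cap U$, and let $\alpha$ realize $f(t_1)$. Choose K\"ahler pairs $(t_j,\alpha_j)\to(t_1,\alpha)$ with $t_j\notin\Sigma$. By Proposition \ref{harm}, for every general $t$ in a fixed disc around $t_1$, the class $P_{t_j,t}\alpha_j$ is K\"ahler and has volume at least $\alpha_j^n$. Passing to the limit and using the density of general points, we get
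$$(t,P_{t_1,t}\alpha)\in{\cal N}\ ,\qquad(P_{t_1,t}\alpha)^n\geq1$$
for all $t$ near $t_1$. Thus the smooth function $F(t):=\ell(P_{t_1,t}\alpha)$ satisfies $F\geq f$ and $F(t_1)=f(t_1)$. Since $\ell$ is linear and independent of $t$, Proposition \ref{harm} also gives $\Delta F(t_1)=0$.

Now let $v$ be harmonic on a disc whose closure lies in $D\cap U$, continuous up to the boundary, and such that $v\leq f$ on the boundary. If $f<v$ somewhere inside, then for small $\varepsilon>0$ the function $f-v-\varepsilon|t|^2$ has an interior minimum point $t_1$. The corresponding function $F-v-\varepsilon|t|^2$ has a local minimum at $t_1$, and its Laplacian there is $-4\varepsilon$. This is impossible.\qed

\begin{thry}\label{curve} If $\dim S=1$ and $U\neq\emptyset$, then every general point belongs to $U$.
\end{thry}
\pf The set $S^*$ of points satisfying (G1) has discrete complement, so it is connected. Let $\Omega\subset S^*$ be the set of points which have a neighborhood whose general points all belong to $U$. It is open and contains $U\cap S^*\neq\emptyset$. It suffices to show that $\Omega$ is closed in $S^*$.

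Suppose that $t_0\in S^*$ belongs to $\bar\Omega\setminus\Omega$, and use the notations above. For $t\in D'\cap U$, apply Lemma \ref{radius} to K\"ahler pairs which approximate a minimizer for $f(t)$. This shows that the disc of radius $c'f(t)^{-n}$ around $t$ is contained in $\Omega$, for a uniform $c'>0$. In other words,
\begin{equation}\label{blow}
f(t)\geq\left(\frac{c'}{|t-t_*|}\right)^{1/n}\qquad\hbox{for all }t\in D'\cap U\ ,\ t_*\in D'\setminus\Omega\ .
\end{equation}

The set $\Omega\setminus U$ is countable and closed in $\Omega$, hence polar. So the positive superharmonic function $f$ extends, by taking lower limits, to a superharmonic function on $D'\cap\Omega$ \cite[Theorem 3.6.1]{Ra}. Put $f:=+\infty$ on $D'\setminus\Omega$. By (\ref{blow}) the extended function is lower semicontinuous, and it satisfies the local super-mean value inequality at every point. It is not identically $+\infty$, because $t_0\in\bar\Omega$. Hence it is superharmonic on $D'$.

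Its mean value over the circle $|t|=r$ is then a finite concave function of $\log r$, so it is $O(\log(1/r))$ as $r\to0$. On the other hand, (\ref{blow}) with $t_*=t_0$ shows that this mean value is at least $(c'/r)^{1/n}$. This is a contradiction.\qed

\subsection{Families over an arbitrary base}

\noindent{\bf Proof of Theorem \ref{main}:} Let $\Sigma$ be the set of non-general points. It has the required form by Lemma \ref{thin}.

1. A general point remains general for the restriction of the family to any holomorphic disc through it. Let $B\subset S$ be a coordinate ball which meets $U$. Every point of $B$ lies on a linear disc in $B$ which meets $U$, so $B\setminus\Sigma\subset U$ by Theorem \ref{curve}. Since $\Sigma$ has empty interior, it follows that $\bar U$ is open. As $S$ is connected, $\bar U=S$. Thus every coordinate ball meets $U$, and $S\setminus\Sigma\subset U$.

2. By 1., the transport of a K\"ahler class is defined along the whole path. The class remains K\"ahler by openness and Corollary \ref{closed}. The same holds for the reversed path.\qed

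The proof identifies the possible exceptional fibres: a fibre can fail to be K\"ahler only if $h^{0,1}$ jumps there, or if one of its subvarieties does not deform in the sense of (G2). This has the following consequence.

\begin{co} In a family with a K\"ahler fibre, let $X_t$ be a fibre with $2h^{0,1}(X_t)=b_1(X_t)$ which has no proper subvariety of positive dimension. Then $X_t$ is K\"ahler.
\end{co}
\pf The minimal value of $h^{0,1}$ in the family is its generic value, which is the value $b_1/2$ taken on $U$. So (G1) holds at $t$ by semicontinuity. Condition (G2) concerns only $Z=X_t$, for which one takes the family itself.\qed

\begin{co} If a family has a projective fibre with $h^{2,0}=0$, then $X_t$ is projective for every $t\notin\Sigma$.
\end{co}
\pf The set $S\setminus\Sigma$ is connected and dense, so $U$ is connected. The Hodge numbers are therefore constant on $U$. A compact K\"ahler manifold with $h^{2,0}=0$ is projective by Kodaira's embedding theorem.\qed

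\end{document}
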